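\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cora}{Corollary A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Ult}{Ult}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\pr}{\mathrm{p}}
\newcommand{\pistol}{0^{\P}}

\title{Homogeneously Suslin Sets from Two Strong Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in the presence of a strong cardinal, sets of reals that can be
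unraveled by Martin's coverings are homogeneously Suslin. In particular, if there
are two strong cardinals, then every analytic set, and indeed every $C$-set, is
homogeneously Suslin. By a theorem of Schlutzenberg, one strong cardinal does not
yield any homogeneously Suslin set that is not coanalytic.
\end{abstract}

\maketitle

\section{Introduction}

Homogeneous trees grew out of Martin's proof \cite{Ma70} that coanalytic games
are determined if there is a measurable cardinal. They have since become a
standard way for large cardinals to act on sets of reals.

\begin{definition}\label{hom}
Let $S$ be a tree on $\omega\times Z$, with projection $\pr[S]$, and let
$S_s=\{u\mid (s,u)\in S\}$. We say that $S$ is \emph{$\kappa$-homogeneous} iff
there are $\kappa$-complete ultrafilters $\mu_s$ on the nonempty sets $S_s$ such
that:\footnote{Some authors require all $S_s$ to be nonempty. For measurable
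$\kappa$ this can be arranged by continuing the tree above the missing $s$ with
decreasing sequences of ordinals below $\kappa$.}
\begin{enumerate}
\item[a)] $\mu_t$ projects to $\mu_s$ whenever $s\subseteq t$;
\item[b)] if $x\in\pr[S]$ and $Y_n\in\mu_{x\res n}$ for all $n$, then there is
$u\in Z^\omega$ with $u\res n\in Y_n$ for all $n$.
\end{enumerate}
The set $\pr[S]$ is then \emph{$\kappa$-homogeneously Suslin}. A set is
\emph{homogeneously Suslin} iff this holds for some uncountable $\kappa$.
\end{definition}

All pointclasses in this paper are boldface. Martin's argument shows that
coanalytic sets are $\kappa$-homogeneously Suslin when $\kappa$ is measurable.
The problem we address is what it takes to get any further homogeneously Suslin
set.

Koepke and Schindler \cite{KS} proved that there are no further ones if
$0^{\mathrm{long}}$ does not exist, or if $V$ is the core model below a
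$\mu$-measurable cardinal. Schlutzenberg \cite{S07,S12} proved the same inside
mice up to, and somewhat beyond, $\pistol$, the sharp for a strong cardinal. In
the other direction, Martin and Steel \cite{MS} showed that all
$\boldsymbol{\Pi}^1_2$ sets are homogeneously Suslin if there is a Woodin
cardinal with a measurable cardinal above it. As far as we know, this is the
weakest hypothesis in the literature that gives a non-coanalytic example. The
region in between was left open in \cite[\S6]{S07}, where it is predicted that
the homogeneously Suslin sets grow in complexity on the way from $\pistol$ to
$M_1$.

We show that the growth begins near the bottom of this region. Recall that the
\emph{$C$-sets} form the least class that contains the open sets and is closed
under complements and the Suslin operation.

\begin{cora}
Suppose that $\kappa<\lambda$ are strong cardinals. Then every $C$-set of reals,
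and in particular every analytic set, is $\kappa$-homogeneously Suslin.
\end{cora}

\begin{remark}
By Schlutzenberg's theorem, the number two cannot be lowered (see Corollary
\ref{sharp}). So Corollary A determines how many strong cardinals are needed for
a homogeneously Suslin set that is not coanalytic. We do not obtain an exact
equiconsistency. For mice, the threshold lies between $\pistol$ and the
hypothesis of Theorem A(1) below.
\end{remark}

The proof uses only a small part of the strength of the two cardinals.

\begin{definition}
A cardinal $\kappa$ is \emph{$\gamma$-strong} iff there is an elementary
$j:V\to M$ with $\crit(j)=\kappa$, $j(\kappa)>\gamma$ and $V_\gamma\subseteq M$.
It is \emph{${<}\lambda$-strong} iff it is $\gamma$-strong for all
$\gamma<\lambda$.

A cardinal $\nu$ is \emph{capturing} iff every subset of $V_{\nu+1}$ belongs to
$\Ult(V,\mu)$ for some normal measure $\mu$ on $\nu$.
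\end{definition}

Capturing is a coarse form of $o(\nu)=\nu^{++}$. It is the hypothesis from which
Neeman \cite{N00,N06} unraveled coanalytic sets, and it holds if $\nu$ is
$(\nu+2)$-strong. Our main result is the following local form of Corollary A.

\begin{thma}\leavevmode
\begin{enumerate}
\item Suppose that $\kappa<\nu$, $\nu$ is capturing and $\kappa$ is
$(\nu+\omega)$-strong. Then every analytic set of reals is
$\kappa$-homogeneously Suslin.
\item Suppose that $\kappa<\lambda$, $\lambda$ is an inaccessible limit of
capturing cardinals and $\kappa$ is ${<}\lambda$-strong. Then every $C$-set of
reals is $\kappa$-homogeneously Suslin.
\end{enumerate}
\end{thma}

The proof is completed in Section 4. We outline it here.

Let $A\subseteq\omega^\omega$. A $\kappa$-homogeneous tree for $A$ has the
following partition property. However its nodes $(s,u)$ are coloured with fewer
than $\kappa$ colours, one can assign a colour to each $s$ so that every $x\in A$
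has a branch with the assigned colours. Conversely, suppose that $T$ is a tree
for $A$ and that $\kappa$ is strong past $T$. Then we can colour each node of $T$
with the measure on $V_\kappa$ that it generates. If $T$ has the partition
property for this colouring, then the assigned colours form a homogeneity system
(Lemma \ref{measures}).

The main step is therefore to find a tree with the partition property for a
given set $X$ of colours. Let $G_X$ be the game in which player I plays integers
and player II plays colours. Take a covering of $G_X$ that unravels the condition
``the moves of I form an element of $A$''. Our tree consists of \emph{finite
parts of strategies} for I in the covering. Given a colouring, we ask II to play
the colours of a branch of this tree. Player I cannot prevent this, because II
can take as her branch the very strategy that I is using, which she learns one
level at a time. Determinacy then provides the assignment of colours (Theorem
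\ref{ramsey}).

This argument does not depend on the complexity of $A$, and it gives a general
link between unraveling and homogeneity.

\begin{thmb}
Suppose that $\kappa$ is a strong cardinal and that $A\subseteq\omega^\omega$ can
be unraveled over every nonempty set $X$. Then $A$ is $\kappa$-homogeneously
Suslin.
\end{thmb}

Theorem A comes from combining this argument with Neeman's unraveling theorem.
We need that theorem with a size bound and with control over finite parts of
strategies, so we prove it in this form in Section 3.

\section{Preliminaries}

We work in ZFC. This section fixes our conventions on games and coverings, which
are due to Martin \cite{Ma85}. We allow game trees to have terminal nodes.

\begin{definition}
A \emph{game tree} is a nonempty set $G$ of finite sequences, called
\emph{positions}, that is closed under initial segments. Player I moves at
positions of even length and player II at positions of odd length. \emph{Round
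$n$} consists of the moves made at lengths $2n$ and $2n+1$. We write $G\res\ell$
for the set of positions of length at most $\ell$, and $[G]$ for the space of
infinite plays, with the usual topology.

For $\ell\le\omega$, an \emph{$\ell$-strategy} for a player $P$ is a nonempty
subtree $\sigma\subseteq G\res\ell$ such that for every $p\in\sigma$ of length
less than $\ell$:
\begin{itemize}
\item if $P$ moves at $p$, then exactly one immediate successor of $p$ is in
$\sigma$;
\item otherwise all immediate successors of $p$ in $G$ are in $\sigma$.
\end{itemize}
We regard $\ell$ and $P$ as part of $\sigma$. A \emph{strategy} is an
$\omega$-strategy.
\end{definition}

Thus a strategy never leaves its owner without a legal move. Declaring that a
player who cannot move loses, we obtain the following form of Borel determinacy.

\begin{fact}[Martin \cite{Ma75,Ma85}]\label{borel}
If $G$ is a game tree and $B\subseteq[G]$ is Borel, then either I has a strategy
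$\sigma$ with $[\sigma]\subseteq B$, or II has a strategy $\tau$ with
$[\tau]\cap B=\emptyset$. We call such strategies \emph{winning}.
\end{fact}

\begin{definition}\label{covering}
A \emph{covering} of $G$ is a triple $(\tilde G,\pi,\Psi)$, where $\tilde G$ is a
game tree and:
\begin{enumerate}
\item[(a)] $\pi:\tilde G\to G$ preserves length and inclusion. The induced
continuous map $[\tilde G]\to[G]$ is also called $\pi$.
\item[(b)] For each $\ell\le\omega$, $\Psi$ sends $\ell$-strategies in $\tilde G$
to $\ell$-strategies in $G$ for the same player, and
$\Psi(\sigma\res\ell')=\Psi(\sigma)\res\ell'$ for $\ell'\le\ell$.
\item[(c)] If $\sigma$ is a strategy in $\tilde G$ and $y\in[\Psi(\sigma)]$, then
$y=\pi(\tilde y)$ for some $\tilde y\in[\sigma]$.
\end{enumerate}
It is a \emph{$k$-covering} iff $\tilde G\res k=G\res k$ and $\pi$ and $\Psi$ are
the identity up to length $k$. It \emph{unravels} $A\subseteq[G]$ iff
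$\pi^{-1}[A]$ is clopen.
\end{definition}

The composition of two $k$-coverings is a $k$-covering. We also need inverse
limits.

\begin{lemma}[Martin]\label{limit}
Suppose that $(G_{i+1},\pi_i,\Psi_i)$ is a $(k+i)$-covering of $G_i$ for each
$i<\omega$. Let $G_\infty=\bigcup_i G_i\res(k+i)$. Then there are
$(k+i)$-coverings $(G_\infty,\pi_{\infty,i},\Psi_{\infty,i})$ of $G_i$ with
$\pi_{\infty,i}=\pi_i\circ\pi_{\infty,i+1}$.
\end{lemma}

\begin{proof}
A position of finite length $\ell$ in $G_\infty$, or an $\ell$-strategy, may be
viewed as one in $G_m$ for any $m\ge i$ with $k+m\ge\ell$. Map it down to $G_i$.
The result does not depend on $m$. For full strategies take unions. This gives
(a) and (b).

For (c), let $\sigma$ be a strategy in $G_\infty$ and put
$\sigma_m=\Psi_{\infty,m}(\sigma)$, so that $\sigma_m=\Psi_m(\sigma_{m+1})$.
Given $y_i\in[\sigma_i]$, choose successively $y_{m+1}\in[\sigma_{m+1}]$ with
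$\pi_m(y_{m+1})=y_m$. Then $\bigcup_{m\geq i} y_m\res(k+m)$ lies in $[\sigma]$
and projects to $y_i$.
\end{proof}

\begin{definition}
For a nonempty set $X$, let $G_X$ be the game tree in which I may play any
integer and II may play any element of $X$. For $A\subseteq\omega^\omega$, let
$A_X\subseteq[G_X]$ be the set of plays in which the moves of I form an element
of $A$. We say that $A$ \emph{can be unraveled over $X$} iff some covering of
$G_X$ unravels $A_X$.
\end{definition}

The next lemma is well known.

\begin{lemma}\label{reflect}
If $\lambda$ is $(\lambda+2)$-strong, then $\lambda$ is capturing and is a limit
of capturing cardinals.
\end{lemma}

\begin{proof}
Let $j:V\to M$ witness the hypothesis. Let $\mu$ be the derived normal measure,
$N=\Ult(V,\mu)$, and $i:N\to M$ the factor map. Call $Z\subseteq V_{\lambda+1}$
\emph{captured} iff it lies in the ultrapower by some normal measure on
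$\lambda$. This depends only on these measures and on the functions
$\lambda\to V_\lambda$, so it is absolute between $V$ and $M$.

Suppose that $\lambda$ is not capturing. This is then true in $M$, and so in $N$,
because $i(\lambda)=\lambda$. Let $Z\in N$ be a counterexample in $N$. The map
$i$ fixes each element of $V_{\lambda+1}$, and $V_{\lambda+1}\subseteq N$. Hence
$i(Z)=Z$, and $Z$ is not captured in $M$. But $\mu$ captures $Z$, which is a
contradiction. So $\lambda$ is capturing in $V$ and in $M$, and the second
assertion follows by reflection.
\end{proof}

\section{Coverings that unravel analytic sets}

In this section we prove Neeman's theorem in the form that we need. The covering
is a version of the rank games of \cite{N00,N06}, and we claim no novelty for the
theorem or the method.

\begin{convention}
Until the end of the proof of Theorem \ref{neeman}, $\nu$ is a capturing
cardinal, $\mathcal W=\mathcal P(V_\nu\times V_{\nu+1})$, and $e$ is an integer.
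The integers $n\ge e$ are called \emph{nodes}, and intervals of nodes are written
as $(e,n]$ and so on. We write $\forall^\mu\alpha$ for ``for $\mu$-almost all
$\alpha$''.
\end{convention}

\begin{definition}
A \emph{guess} is a pair $g=(\mu,f)$, where $\mu$ is a normal measure on $\nu$
and $f$ is a function on $\nu$ with $f(\alpha)\subseteq V_\alpha\times
V_{\alpha+1}$. We set
\[
W(g)=\{(a,B)\in V_\nu\times V_{\nu+1}\mid
\forall^\mu\alpha\ \ (a,B\cap V_\alpha)\in f(\alpha)\}.
\]
\end{definition}

Each $W\in\mathcal W$ is coded by a subset of $V_{\nu+1}$, so $W=[f]_\mu$ for
some $f$ and some normal $\mu$. By \L o\'s's theorem, \emph{every
$W\in\mathcal W$ is $W(g)$ for some guess $g$}.

\begin{definition}
A \emph{parent function} assigns to each node $n>e$ a parent in $[e,n)$. A
\emph{chain} is a sequence $e=m_0<m_1<\cdots$ in which $m_i$ is the parent of
$m_{i+1}$ for every $i$.

We order the nodes linearly by inserting them one at a time, placing $n$
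immediately below its parent. Call this order $\prec$. Its largest element is
$e$. Let
\[
L_n=\{l\in(e,n)\mid l\prec n\}.
\]
\end{definition}

If $m$ is the parent of $n$, then $L_n=\{l\in(e,n)\mid l\prec m\}$, and
$L_m\subseteq L_n$.

\begin{lemma}\label{parent}
Let $G$ be a game tree, and let $A\subseteq[G]$ be obtained by the Suslin
operation from open sets. Then one can assign to each position of length $2n$,
for $n>e$, a parent for $n$ in such a way that $y\in A$ iff the parent function
along $y$ has a chain.
\end{lemma}

\begin{proof}
Write $A=\bigcup_{z\in\omega^\omega}\bigcap_{l\ge1}A_{z\res l}$ with each $A_s$
open. Let $s_e=\emptyset$, and let $\langle s_n\mid n>e\rangle$ list each
nonempty element of $\omega^{<\omega}$ infinitely often. Declare $e$ to be
\emph{active}. Call $n>e$ active along $y$ iff every infinite play extending
$y\res 2n$ lies in $A_{s_n}$ and there is an active $m<n$ such that $s_m$ is
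$s_n$ without its last term. The least such $m$ is the parent of $n$. Inactive
nodes get the parent $e$.

A chain consists of active nodes, and so gives a witness $z$ for $y\in A$.
Conversely, let $z$ be a witness. Since the sets $A_s$ are open, for each $l$
there is an active $n$ with $s_n=z\res l$. The least such nodes form a chain.
\end{proof}

\begin{definition}\label{almost}
Suppose that we are given a parent function on $(e,n]$ and, for each $i\in(e,n]$,
a function $g_i$ from $\nu^{L_i}$ to guesses. For a tuple $\bar\alpha$ whose
domain includes $L_i$, we write $g_i(\bar\alpha)$ for $g_i(\bar\alpha\res L_i)$.
We suppress restrictions in the same way for other functions. Let
$\mu_i(\bar\alpha)$ be the measure of this guess, and let
$f_i(\bar\alpha;\beta)$ be the value of its function at $\beta$.

Let $i_1\prec\dots\prec i_d$ list $(e,n]$. A statement $\varphi$ holds for
\emph{almost all} $\bar\alpha\in\nu^{(e,n]}$ iff
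\[
\forall^{\mu_{i_1}(\bar\alpha)}\alpha_{i_1}\ \cdots\
\forall^{\mu_{i_d}(\bar\alpha)}\alpha_{i_d}\ \ \varphi(\bar\alpha).
\]
\end{definition}

This makes sense because the variables in $L_i$ are quantified before $\alpha_i$,
and it defines a $\nu$-complete ultrafilter. No measure $\mu_i$ depends on a
variable $\alpha_l$ with $l>i$. So a statement that holds almost everywhere
continues to do so when later nodes are added.

When $n$ has the parent $m$, we split $\bar\alpha\in\nu^{(e,n)}$ as
\begin{equation}\label{split}
\bar\alpha=(\bar\xi,\alpha,\bar\zeta),\qquad
\bar\xi=\bar\alpha\res L_n,\quad\alpha=\alpha_m,
\end{equation}
where $\bar\zeta$ lists the variables $\prec$-above $m$. If $m=e$, then $\alpha$
and $\bar\zeta$ are absent. Writing $\beta=\alpha_n$, the variables in $(e,n]$
are quantified in the order $\bar\xi,\beta,\alpha,\bar\zeta$.

\begin{lemma}\label{normal}
Suppose that $m\ne e$ in \eqref{split}, and fix $\bar\xi$.
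\begin{enumerate}
\item If $h(\alpha,\bar\zeta)\in V_\alpha$ almost everywhere, then $h$ is
constant almost everywhere.
\item If $h(\alpha,\bar\zeta)\subseteq V_\alpha$ almost everywhere, then there is
$B\subseteq V_\nu$ such that $h(\alpha,\bar\zeta)=B\cap V_\alpha$ almost
everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $\nu$-completeness to remove the dependence on $\bar\zeta$, and then
use the normality of $\mu_m(\bar\xi)$. For (2), let $B$ be the set of $z$ that
lie in $h(\alpha,\bar\zeta)$ almost everywhere. If the conclusion fails, choose
an element of $h(\alpha,\bar\zeta)\mathbin{\triangle}(B\cap V_\alpha)$ almost
everywhere. By (1) it is almost always the same element, contrary to the
definition of $B$.
\end{proof}

\begin{lemma}\label{select}
Suppose that the parent function and the functions $g_i$ are given on all of
$(e,\omega)$. Let $J\subseteq(e,\omega)$ be a wellordered initial segment of
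$\prec$. For each $n>e$, let $\varphi_n$ be a statement about
$\bar\alpha\res(J\cap(e,n])$ that holds almost everywhere. Then some
$\bar\alpha\in\nu^J$ satisfies every $\varphi_n$.
\end{lemma}

\begin{proof}
The variables in $J\cap(e,n]$ are quantified first, so the other quantifiers can
be dropped from $\varphi_n$. Choose $\alpha_i$ by $\prec$-recursion on $i\in J$.
We maintain that each $\varphi_n$ is true when the values already chosen are
substituted and the remaining variables are quantified as in Definition
\ref{almost}. Each $\varphi_n$ has finitely many variables, so this persists at
limit stages. At stage $i$, the measure $\mu_i(\bar\alpha)$ is already
determined, and each $n\ge i$ requires $\alpha_i$ to lie in one set of measure
one. These countably many sets have a common element.
\end{proof}

\begin{thm}[Neeman]\label{neeman}
Let $\nu$ be capturing, let $G\in V_\nu$ be a game tree, and let $k<\omega$.
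Suppose that $A\subseteq[G]$ is obtained by the Suslin operation from open sets.
Then $A$ is unraveled by a $k$-covering $(\tilde G,\pi,\Psi)$ with
$\tilde G\in V_{\nu+\omega}$.
\end{thm}

\begin{proof}
Take $e$ with $2e\ge k$, and assign parents as in Lemma \ref{parent}. We write
$a_n$ and $b_n$ for the moves of round $n$ in $G$, and
$p_n=(a_0,b_0,\dots,a_n,b_n)$.

In $\tilde G$ the players make legal moves $a_n,b_n$ of $G$ together with
auxiliary moves, which $\pi$ erases. The first auxiliary move is a set
$W_e\in\mathcal W$, which II plays together with $b_e$. Together with $a_{e+1}$,
player I announces one of two modes.

\smallskip
\emph{Rank mode.} In round $n>e$, let $m$ be the parent of $n$.
\begin{itemize}
\item I plays $a_n$ and a set $B_n$ with $(a_{m+1},B_n)\in W_m$.
\item II plays $b_n$ and a set $W_n\in\mathcal W$ with $(p_n,W_n)\in B_n$.
\end{itemize}

\emph{Branch mode.} The play is divided into phases. A phase begins after round
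$m$, with a \emph{current node} $m$ and a \emph{current set} $W$. For the first
phase these are $e$ and $W_e$.
\begin{itemize}
\item I plays $a_{m+1}$ and a set $B\subseteq V_\nu$ with $(a_{m+1},B)\notin W$.
\item II plays a \emph{challenge} $(p,g)$. Here $p\in G$ extends
$p_m\cat a_{m+1}$, it has length $2n+2$ for some $n>m$, and $m$ is the parent of
$n$ along $p$. Also, $g=(\mu,f)$ is a guess such that
$\forall^\mu\beta\ (p,f(\beta))\notin B$.
\item The moves $b_{m+1},\dots,a_n,b_n$ are dictated by $p$, with $b_{m+1}$
played together with the challenge. The next phase has current node $n$ and
current set $W(g)$.
\end{itemize}

Clearly $\tilde G\in V_{\nu+\omega}$. In rank mode, $W_n$ has smaller
set-theoretic rank than $W_m$ when $m$ is the parent of $n$. So an infinite play
in rank mode has no chain. In an infinite play in branch mode, the current nodes
form a chain. Hence $\pi^{-1}[A]$ is the set of infinite plays in branch mode,
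which is clopen.

\smallskip
We now define $\Psi(\sigma)$ for an $\ell$-strategy $\sigma$. On the first $2e+1$
moves it copies $\sigma$. After that we proceed by recursion on the rounds,
making all choices according to a fixed wellorder. To $p_e\in\Psi(\sigma)$ we
attach a position $r_e\in\sigma$ with $\pi(r_e)=p_e$. To $p_n\in\Psi(\sigma)$,
for $n>e$, we attach a function $g_n$ as in Definition \ref{almost}, a function
$r_n$ on $\nu^{(e,n]}$, and a function $q_n$ on $\nu^{L_n}$. If $m$ is the parent
of $n$, the following will hold almost everywhere.
\begin{enumerate}
\item[(R)] $r_n(\bar\alpha)$ is a position of $\sigma$ in rank mode that extends
$r_{n-1}(\bar\alpha)$ and projects to $p_n$. Its move $W_n$ is
$f_n(\bar\alpha;\alpha_n)$.
\item[(B)] $q_n(\bar\xi)$ is a position of $\sigma$ in branch mode, of length
greater than $2m+2$, that projects to an initial segment of $p_n$. If $m\ne e$,
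it extends $q_m(\bar\xi)$.
\end{enumerate}
In round $n$ we use the notation \eqref{split}. We write $W_e$ for the auxiliary
move in $r_e$. We let $W^m(\bar\xi)$ be $W(g_m(\bar\xi))$ if $m\ne e$, and $W_e$
if $m=e$. Outside the relevant sets of measure one, our functions are defined
arbitrarily.

\medskip
$\bullet$ Suppose that $\sigma$ belongs to II. Let $r_e=q_e$ be the position
given by the reply of $\sigma$ in round $e$, and let $\Psi(\sigma)$ play its move
$b_e$. We also maintain that $q_n(\bar\xi)$ projects to $p_n$, and that a phase
with current node $n$ and current set $W(g_n(\bar\xi))$ may begin there.

Let I play $a_n$ at $p_{n-1}$, and let $m$ be the parent of $n$. Define
$Y(\bar\alpha)$ to be the set of pairs $(p_{n-1}\cat(a_n,b),W)$ such that
$\sigma$ replies $(b,W)$ to some legal rank mode move $(a_n,B)$ at
$r_{n-1}(\bar\alpha)$. Almost everywhere, $Y(\bar\alpha)$ meets every $B$ for
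which $(a_{m+1},B)$ belongs to the move $W_m$ of $r_{n-1}(\bar\alpha)$. Put
\[
B(\bar\xi)=V_\nu\setminus\{z\mid z\in Y(\bar\xi,\alpha,\bar\zeta)
\text{ for almost all }(\alpha,\bar\zeta)\}.
\]
When $m=e$, this means $B(\bar\xi)=V_\nu\setminus Y(\bar\xi)$.

\begin{claim}
For almost all $\bar\xi$, we have $(a_{m+1},B(\bar\xi))\notin W^m(\bar\xi)$.
\end{claim}

\begin{proof}
If $m=e$, this holds because $Y(\bar\xi)$ does not meet $B(\bar\xi)$. Let
$m\ne e$, and suppose that the claim fails. For almost all $\bar\xi$ and $\alpha$
we then have $(a_{m+1},B(\bar\xi)\cap V_\alpha)\in f_m(\bar\xi;\alpha)$. So
$Y(\bar\xi,\alpha,\bar\zeta)$ meets $B(\bar\xi)\cap V_\alpha$ almost everywhere.
By Lemma \ref{normal}(1), a single $z\in B(\bar\xi)$ lies in
$Y(\bar\xi,\alpha,\bar\zeta)$ for almost all $(\alpha,\bar\zeta)$. This
contradicts the definition of $B(\bar\xi)$.
\end{proof}

Thus $(a_{m+1},B(\bar\xi))$ is a legal branch mode move at $q_m(\bar\xi)$. Let
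$(p(\bar\xi),g_n(\bar\xi))$ be the challenge with which $\sigma$ replies. By the
rule for challenges, for almost all $(\bar\xi,\beta,\alpha,\bar\zeta)$ we have
\begin{equation}\label{inY}
(p(\bar\xi),f_n(\bar\xi;\beta))\in Y(\bar\xi,\alpha,\bar\zeta).
\end{equation}
In particular $p(\bar\xi)$ has the form $p_{n-1}\cat(a_n,b)$. Since $G\in V_\nu$,
the move $b$ takes one value $b_n$ almost everywhere. Let $\Psi(\sigma)$ play
$b_n$, and let $q_n(\bar\xi)$ be the position at the end of this phase. By
\eqref{inY}, we can extend $r_{n-1}(\bar\alpha)$ within $\sigma$ by a round in
which II plays $(b_n,f_n(\bar\xi;\beta))$. This defines $r_n$, and all
requirements are met.

\medskip
$\bullet$ Suppose that $\sigma$ belongs to I. Given $p_e$, let $Q_e$ be the set
of positions of $\sigma$ that project to $p_e$ and at which $\sigma$ announces
branch mode. Let $W_e$ be the set of pairs $(a,B)$ that $\sigma$ plays at
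positions in $Q_e$. Let $r_e$ be the position over $p_e$ in which II plays this
set $W_e$. If $\sigma$ announced branch mode at $r_e$, then its move would be
both in $W_e$ and outside it. So $\sigma$ announces rank mode at $r_e$.

For $n>e$ we also maintain a set $Q_n(\bar\xi)$ of positions of $\sigma$. Each of
them extends $q_n(\bar\xi)$, projects to $p_n$, and is at the beginning of a
phase with current node $n$. The set $W(g_n(\bar\xi))$ will be exactly the set of
moves that $\sigma$ makes at these positions.

Let $p_{n-1}$ be given, and let $m$ be the parent of $n$. The move of $\sigma$ at
$r_{n-1}(\bar\alpha)$ has the form $(a_n,B_n(\bar\alpha))$, with one value $a_n$
almost everywhere. Let $\Psi(\sigma)$ play $a_n$. If $m=e$, set
$B(\bar\xi)=B_n(\bar\xi)$. If $m\ne e$, then
$(a_{m+1},B_n(\bar\alpha))\in f_m(\bar\xi;\alpha)$ almost everywhere, and Lemma
\ref{normal}(2) gives $B(\bar\xi)$ with
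\begin{equation}\label{trace}
B_n(\bar\xi,\alpha,\bar\zeta)=B(\bar\xi)\cap V_\alpha
\quad\text{almost everywhere.}
\end{equation}
In both cases $(a_{m+1},B(\bar\xi))\in W^m(\bar\xi)$. So $\sigma$ makes this move
at some position in $Q_m(\bar\xi)$. Let $q_n(\bar\xi)$ be such a position
followed by that move.

Now let II play $b_n$ in $G$. Let $Q_n(\bar\xi)$ consist of the positions reached
from $q_n(\bar\xi)$ by a legal challenge with first coordinate $p_n$, followed by
the dictated moves. Choose a guess $g_n(\bar\xi)$ such that $W(g_n(\bar\xi))$ is
the set of moves that $\sigma$ makes at these positions. This is the only place
where we use that $\nu$ is capturing.

The challenge $(p_n,g_n(\bar\xi))$ is not legal at $q_n(\bar\xi)$. Otherwise it
would lead to a position in $Q_n(\bar\xi)$ with current set $W(g_n(\bar\xi))$,
and the move of $\sigma$ there would be both in this set and outside it. It
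follows that
\[
\forall^{\mu_n(\bar\xi)}\beta\quad(p_n,f_n(\bar\xi;\beta))\in B(\bar\xi).
\]
If $m\neq e$, then $\beta$ is quantified before $\alpha$, so this pair lies in
$V_\alpha$ almost everywhere and we can use \eqref{trace}. In both cases the pair
lies in $B_n(\bar\alpha)$ almost everywhere. So $(b_n,f_n(\bar\xi;\beta))$ is a
legal reply in rank mode, and playing it defines $r_n$.

\medskip
This completes the definition of $\Psi$. A move of II in round $n$ was computed
from $\sigma\res(2n+2)$. A move of I in round $n$ was computed from
$\sigma\res(2n+1)$, as were the objects attached to $p_{n-1}$ that it uses. So
Definition \ref{covering}(b) holds. It remains to verify (c).

\begin{claim}
If $\sigma$ is a strategy and $y\in[\Psi(\sigma)]$, then $y$ lifts to $[\sigma]$.
\end{claim}

\begin{proof}
Let $J$ be the wellfounded part of $\prec$ on $(e,\omega)$, computed along $y$.

$\blacktriangleright$ Suppose that $J=(e,\omega)$. By Lemma \ref{select}, one
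$\bar\alpha$ satisfies (R) for all $n$. Then $\bigcup_n r_n(\bar\alpha)$ is a
lift of $y$.

$\blacktriangleright$ Suppose that $J\ne(e,\omega)$. Let $m_0=e$, and let
$m_{i+1}$ be the least integer $n\notin J$ with $n\prec m_i$. We show by
induction that $L_{m_i}\subseteq J$ and that $m_i$ is the parent of $m_{i+1}$. If
$L_{m_i}\subseteq J$, then $m_{i+1}>m_i$. Every node $l<m_{i+1}$ with
$l\prec m_i$ lies in $J$, and therefore $l\prec m_{i+1}$. So $m_{i+1}$ was
inserted immediately below $m_i$, and $L_{m_{i+1}}\subseteq J$.

Thus (B) for $n=m_i$ mentions only variables in $J$. By Lemma \ref{select}, one
$\bar\alpha\in\nu^J$ satisfies (B) for all $n=m_i$ with $i\ge1$. Then
$\bigcup_{i\ge1}q_{m_i}(\bar\alpha)$ is a lift of $y$.
\end{proof}

So $(\tilde G,\pi,\Psi)$ is a $k$-covering that unravels $A$.
\end{proof}

Iterating as in Martin's proof of Borel determinacy, we reach all $C$-sets.

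\begin{cor}\label{csets}
Let $\lambda$ be an inaccessible limit of capturing cardinals, let
$G\in V_\lambda$ be a game tree, and let $k<\omega$. Then every $C$-set
$A\subseteq[G]$ is unraveled by a $k$-covering whose tree is in $V_\lambda$.
\end{cor}

\begin{proof}
We use induction on the stage at which $A$ is generated from the open sets,
simultaneously for all $G$ and $k$. Taking continuous preimages does not raise
this stage. Open sets are covered by Theorem \ref{neeman}, and a covering that
unravels a set also unravels its complement.

Suppose that $A$ results from the Suslin operation applied to sets
$A^0,A^1,\dots$ from earlier stages. Let $G_0=G$, and let $G_{i+1}\in V_\lambda$
be the tree of a $(k+i)$-covering of $G_i$ that unravels the preimage of $A^i$.
The limit $G_\infty$ of Lemma \ref{limit} lies in $V_\lambda$, and in it the
preimage of every $A^i$ is clopen. Apply Theorem \ref{neeman} to $G_\infty$, with
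a capturing $\nu<\lambda$ above its rank, and compose the coverings.
\end{proof}

\section{Homogeneity}

In this section we prove Theorems A and B. We begin with the partition property
described in the introduction.

\begin{definition}
Let $X$ be a nonempty set. A tree $T$ on $\omega\times Z$ is \emph{$X$-Ramsey}
iff for every $c:T\to X$ there is $\tau:\omega^{<\omega}\to X$ with the following
property. For every $x\in\pr[T]$ there is $u\in Z^\omega$ such that
\begin{equation}\label{match}
(x\res n,u\res n)\in T\quad\text{and}\quad c(x\res n,u\res n)=\tau(x\res n)
\qquad\text{for all }n\ge1.
\end{equation}
\end{definition}

The next theorem uses no large cardinals.

\begin{thm}\label{ramsey}
Let $A\subseteq\omega^\omega$, and suppose that $(\tilde G,\pi,\Psi)$ is a
covering of $G_X$ that unravels $A_X$. Then $A$ is the projection of an
$X$-Ramsey tree $T$. If $\delta$ is a limit ordinal and
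$G_X,\tilde G\in V_\delta$, then $T$ can be taken in $V_\delta$.
\end{thm}

\begin{proof}
Let $\tilde A=\pi^{-1}[A_X]$. We first deal with the possibility that I wins by
leaving II without a move. Define the \emph{lost} positions of $\tilde G$
inductively. A position at which II moves is lost iff all its immediate
successors are lost. A position at which I moves is lost iff some immediate
successor is lost. The induction assigns an ordinal rank to each lost position.
Fix a function $\rho$ that chooses, at each lost position where I moves, a lost
successor of smaller rank.

If I follows $\rho$ from a lost position, then he always has a move, and the play
is finite. From a position that is not lost, II can always move so that no later
position is lost.

Call an $\ell$-strategy $\sigma$ for I in $\tilde G$ \emph{tidy} iff
\begin{itemize}
\item every position in $\sigma$ that is not lost has an extension in $\tilde A$,
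and
\item all moves of $\sigma$ at lost positions are given by $\rho$.
\end{itemize}
If $\sigma$ is a tidy strategy, then $[\sigma]\subseteq\tilde A$. Indeed, an
infinite play by $\sigma$ passes through no lost position, and $\tilde A$ is
closed.

We now define $T$. Put $(s,u)\in T$ iff $s$ and $u$ have the same finite length
$n$ and, for $i<n$, we have $u(i)=(\sigma_i,p_i)$, where:
\begin{enumerate}
\item[(i)] $\sigma_i$ is a tidy $(2i+1)$-strategy for I in $\tilde G$;
\item[(ii)] $p_i\in\Psi(\sigma_i)$ has length $2i+1$, and the moves of I in $p_i$
are $s\res(i+1)$;
\item[(iii)] $\sigma_h=\sigma_i\res(2h+1)$ and $p_h\subseteq p_i$ for $h<i$.
\end{enumerate}
Let $Z$ be a nonempty set such that $T$ is a tree on $\omega\times Z$. The bound
on the rank of $T$ is clear.

\begin{claim}\label{subset}
$\pr[T]\subseteq A$.
\end{claim}

\begin{proof}
Let $(x,u)\in[T]$. Then $\sigma=\bigcup_i\sigma_i$ is a tidy strategy, and
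$y=\bigcup_ip_i$ lies in $[\Psi(\sigma)]$. So $y=\pi(\tilde y)$ for some
$\tilde y\in[\sigma]\subseteq\tilde A$. Hence $y\in A_X$, that is, $x\in A$.
\end{proof}

Fix $c:T\to X$. Let $H$ be the game played like $\tilde G$, except that in round
$n$ player II also plays an arbitrary $u(n)\in Z$. Consider an infinite play
$(\tilde y,u)$ of $H$, and write $\pi(\tilde y)=(x(0),t(0),x(1),t(1),\dots)$.
Player II wins this play iff $\tilde y\notin\tilde A$ or
\begin{equation}\label{win}
(x\res n,u\res n)\in T\quad\text{and}\quad c(x\res n,u\res n)=t(n-1)
\qquad\text{for all }n\ge1.
\end{equation}
The payoff is Borel, so Fact \ref{borel} applies.

\begin{claim}\label{diagonal}
Player I has no winning strategy in $H$.
\end{claim}

\begin{proof}
Suppose that $\sigma^*$ is one. We may assume that $\sigma^*$ follows $\rho$ once
a lost position of $\tilde G$ has been reached, since this change creates no new
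infinite plays. For $v\in Z^n$, let $\sigma^*_v$ be the $(2n+1)$-strategy for I
in $\tilde G$ obtained from $\sigma^*$ by taking the additional moves of II to be
$v$.

Each $\sigma^*_v$ is tidy. To see this, let $\tilde p\in\sigma^*_v$ be a position
that is not lost. Then II can continue from $\tilde p$ against $\sigma^*$
forever. The resulting play is won by I, so it lies in $\tilde A$.

We define $x$, $t$ and $u$ by recursion. Suppose that $x\res n$, $t\res n$ and
$u\res n$ are known, with $(x\res n,u\res n)\in T$. Let
$\sigma_n=\sigma^*_{u\res n}$. If $n>0$, then
$\sigma_n\res(2n-1)=\sigma_{n-1}$. By Definition \ref{covering}(b), the position
$(x(0),t(0),\dots,x(n-1),t(n-1))$ therefore lies in $\Psi(\sigma_n)$. Let $x(n)$
be the move of $\Psi(\sigma_n)$ there, and let $p_n$ be the resulting position.
Set
\[
u(n)=(\sigma_n,p_n),\qquad t(n)=c\big(x\res(n+1),u\res(n+1)\big).
\]
The pair to which $c$ is applied is in $T$, by (i)--(iii). So the recursion
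continues, and \eqref{win} holds.

Let $\sigma=\bigcup_n\sigma_n$. The play $\bigcup_np_n$ lies in $[\Psi(\sigma)]$,
so it has a lift $\tilde y\in[\sigma]$. By the definition of $\sigma$, the pair
$(\tilde y,u)$ is an infinite play of $H$ according to $\sigma^*$. It satisfies
\eqref{win}, so II wins it. This is a contradiction.
\end{proof}

Hence II has a winning strategy in $H$. Erasing the moves $u(n)$ gives a strategy
$\tilde\tau$ for II in $\tilde G$ such that every
$\tilde y\in[\tilde\tau]\cap\tilde A$ satisfies \eqref{win} for some $u$. For
nonempty $s\in\omega^{<\omega}$, let $\tau(s)$ be the last reply of
$\Psi(\tilde\tau)$ when I plays $s$. Let $\tau(\emptyset)$ be arbitrary.

Let $x\in A$. The play of $x$ against $\Psi(\tilde\tau)$ lifts to an element of
$[\tilde\tau]\cap\tilde A$. So some $u$ satisfies \eqref{match}. In particular
$A\subseteq\pr[T]$. Together with Claim \ref{subset}, this shows that $\pr[T]=A$.
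Since $c$ was arbitrary and $T$ does not depend on $c$, the tree $T$ is
$X$-Ramsey.
\end{proof}

Next we turn colours into measures. The device of attaching to each node of a
tree the measure that it generates under a strong embedding comes from Woodin's
work on absolutely complemented trees; see \cite{St}.

\begin{definition}
For an inaccessible $\kappa$, let $X_\kappa$ be the set of all $\kappa$-complete
ultrafilters, principal or not, on the sets $(V_\kappa)^n$ for $n<\omega$.
\end{definition}

\begin{lemma}\label{measures}
Suppose that $\kappa$ is $\gamma$-strong and that $T\in V_\gamma$ is an
$X_\kappa$-Ramsey tree. Then $\pr[T]$ is $\kappa$-homogeneously Suslin.
\end{lemma}

\begin{proof}
Let $j:V\to M$ witness that $\kappa$ is $\gamma$-strong, and let $A=\pr[T]$. We
may assume that $A\ne\emptyset$. Let $D$ be the set of finite initial segments of
elements of $A$. Define a tree $S$ on $\omega\times V_\kappa$ to consist of all
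pairs
\[
\big(s,\langle(R,v(i))\mid i<|s|\rangle\big)
\]
such that $s\in D$, $R\in V_\kappa$ is a tree on $\omega\times V_\kappa$ with
$\pr[R]\subseteq A$, and $(s,v)\in R$. A branch of $S$ names a single tree $R$
and a branch of it. So $\pr[S]\subseteq A$.

For a finite or infinite sequence $u$, let $\hat u$ be the sequence with
$\hat u(i)=(T,u(i))$. We have $T\in V^M_{j(\kappa)}$. Also $j(A)=A$, and
$\pr[T]^M=A$ by absoluteness. Hence $\hat u\in j(S_s)$ whenever $(s,u)\in T$ and
$s\in D$. Colour $T$ by
\[
c(s,u)=\{Y\subseteq(V_\kappa)^{|s|}\mid\hat u\in j(Y)\}\in X_\kappa,
\]
and let $\tau$ be given by the Ramsey property. Let $\mu_s=\tau(s)$ for nonempty
$s\in D$, and let $\mu_\emptyset$ be the trivial measure.

Fix $x\in A$, and let $u$ satisfy \eqref{match}. Then $\mu_{x\res n}$ is derived
from $j$ and $\hat u\res n$ for every $n$. So these measures concentrate on the
sets $S_{x\res n}$ and project to one another. Every $s\in D$ is an initial
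segment of such an $x$, so Definition \ref{hom}a) holds.

Suppose that $Y_n\in\mu_{x\res n}$ for all $n$. Let $U$ be the tree of finite
sequences $v$ such that $v\res n\in Y_n$ for all $n\le|v|$. Then $\hat u$ is a
branch of $j(U)$. By absoluteness $j(U)$ is illfounded in $M$, and by
elementarity $U$ is illfounded. This proves Definition \ref{hom}b). Taking
$Y_n=S_{x\res n}$ also shows that $x\in\pr[S]$. So $S$ is $\kappa$-homogeneous
and $\pr[S]=A$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem B]
Since $A$ can be unraveled over $X_\kappa$, Theorem \ref{ramsey} gives an
$X_\kappa$-Ramsey tree $T$ with $\pr[T]=A$. Apply Lemma \ref{measures} with any
$\gamma$ above the rank of $T$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $X=X_\kappa$, and note that $G_X\in V_{\kappa+\omega}$.

(1) Let $A$ be analytic. Then $A_X$ is obtained by the Suslin operation from
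clopen subsets of $[G_X]$, and $G_X\in V_\nu$. By Theorem \ref{neeman}, $A_X$ is
unraveled by a covering whose tree is in $V_{\nu+\omega}$. By Theorem
\ref{ramsey}, $A$ is the projection of an $X$-Ramsey tree in $V_{\nu+\omega}$.
Now apply Lemma \ref{measures} with $\gamma=\nu+\omega$.

(2) Let $A$ be a $C$-set. Then $A_X$ is a $C$-set in $[G_X]$. By Corollary
\ref{csets} and Theorem \ref{ramsey}, $A$ is the projection of an $X$-Ramsey tree
$T\in V_\lambda$. Apply Lemma \ref{measures} with some $\gamma<\lambda$ above the
rank of $T$.
\end{proof}

\begin{proof}[Proof of Corollary A]
By Lemma \ref{reflect}, $\lambda$ is an inaccessible limit of capturing
cardinals. So Theorem A(2) applies.
\end{proof}

Lemma \ref{measures} also gives a description of homogeneity that does not
mention measures.

\begin{cor}
Suppose that there is a proper class of strong cardinals, and let
$A\subseteq\omega^\omega$. Then $A$ is $\kappa$-homogeneously Suslin for
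arbitrarily large $\kappa$ iff for every nonempty set $X$, $A$ is the projection
of an $X$-Ramsey tree.
\end{cor}

\begin{proof}
($\Leftarrow$) This follows from Lemma \ref{measures}.

($\Rightarrow$) If $S$ is $\kappa$-homogeneous and $|X|<\kappa$, then $S$ is
$X$-Ramsey. Given $c$, let $\tau(s)$ be the value that $c(s,\cdot)$ takes
$\mu_s$-almost everywhere, and use Definition \ref{hom}b).
\end{proof}

Finally, we check that neither of the two cardinals in Theorem A can be omitted.
Recall that $\pistol$ is the least mouse with a top extender whose critical point
$\eta$ is such that the mouse cut at $\eta$ has a strong cardinal. It exists if
there are two strong cardinals; see \cite{Ze}.

\begin{fact}[Schlutzenberg, {\cite[\S6]{S07}}, \cite{S12}]\label{farmer}
Let $N$ be $\pistol$ cut at the critical point of its top extender. Then $N$
satisfies ZFC and ``every homogeneously Suslin set is coanalytic''.
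\end{fact}

\begin{cor}\label{sharp}
Suppose that $\pistol$ exists. Then each of the following statements is true in
some transitive model of ZFC in which every homogeneously Suslin set is
coanalytic.
\begin{enumerate}
\item There is a strong cardinal.
\item There is a proper class of capturing cardinals, and every analytic set can
be unraveled over every nonempty set.
\end{enumerate}
\end{cor}

\begin{proof}
The model $N$ of Fact \ref{farmer} witnesses (1). Let $\kappa$ be strong in $N$.
By Lemma \ref{reflect} and Theorem \ref{neeman}, $V_\kappa^N$ satisfies (2). It
has the same reals as $N$, and its homogeneous trees are homogeneous in $N$.
\end{proof}

\begin{remark}
Part (1) shows that Corollary A fails with one strong cardinal in place of two.
Part (2) shows that the strong cardinal cannot be dropped from Theorem B. In that
model the analytic sets have $X$-Ramsey trees for all $X$, and yet the
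non-Borel ones are not homogeneously Suslin.
\end{remark}

\end{document}
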